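\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\av}[2]{\langle #1\rangle_{#2}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Optimal Weighted $L^p$ Estimates for Elliptic Homogenization\\ in Lipschitz Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study weighted $W^{1,p}$ estimates for second-order elliptic systems in Lipschitz domains.
For every $1<p<\infty$ and every $A_p$ weight, the estimate is equivalent to two reverse H\"older inequalities, one for the system and one for its adjoint.
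For periodic VMO coefficients, it holds uniformly under dilations and translations if and only if it holds for the homogenized and the frozen coefficients.
For the weights $\dist(x,\partial\Omega)^\sigma$ we find the exact set of pairs $(p,\sigma)$ for which it holds for all symmetric systems in all Lipschitz domains.
In particular, the unweighted range $|\frac1p-\frac12|\le\frac1{2d}$ is optimal in every dimension $d$.
For nonsymmetric systems we obtain a range determined by the angle of the numerical range.

\medskip
\noindent{\it MR (2020) Subject Classification}: 35B27; 35J57; 42B37.
\end{abstract}

\section{Introduction}

This paper concerns weighted gradient estimates for the Dirichlet problem
\begin{equation}\label{DP}
-\dv\big(A(x/\e)\nabla u_\e\big)=\dv f \quad\text{in }\Omega,\qquad u_\e=0\quad\text{on }\partial\Omega,
\end{equation}
in a bounded Lipschitz domain $\Omega\subset\R^d$, $d\ge2$.
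The matrix $A=(a_{ij}^{\alpha\beta}(y))$, with $1\le i,j\le d$ and $1\le\alpha,\beta\le m$, is real, measurable and \emph{elliptic}: for some $\mu>0$,
\begin{equation}\label{ell}
A(y)\xi\cdot\xi\ge\mu|\xi|^2\quad\text{for a.e. $y$ and all }\xi\in\R^{m\times d},\qquad \|A\|_\infty\le\mu^{-1}.
\end{equation}
It is \emph{symmetric} if it equals its adjoint $A^*$, and \emph{admissible} if it is elliptic, 1-periodic and in $\mathrm{VMO}(\R^d)$.
For an elliptic $A$, put $T_Af=\nabla u$, where $u\in H^1_0(\Omega)$ solves $-\dv(A\nabla u)=\dv f$.
We say that $W(A,p,\omega)$ holds if
\begin{equation}\label{W}
\int_\Omega|T_Af|^p\,\omega\,dx\le C\int_\Omega|f|^p\,\omega\,dx\qquad\text{for all }f\in L^\infty(\Omega).
\end{equation}

For VMO coefficients and sufficiently flat boundaries, \eqref{W} is known for large classes of weights; see \cite{AMP,MMS}, and \cite{WX} for homogenization.
In a general Lipschitz domain its validity depends on the individual weight.
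Shen \cite{S20}, extending his unweighted criterion \cite{S05}, characterized \eqref{W} when $p=2$ and $\omega\in A_1$.
In that case he also showed that the estimate for \eqref{DP} follows from the estimates for the homogenized matrix and the ball averages of $A$.
He deduced \eqref{W} for symmetric admissible matrices, $p=2$ and $\omega=\delta^\sigma$, where
\[
\delta(x)=\dist(x,\partial\Omega)
\]
and $|\sigma|<1$.
Recent work of Barton, Mayboroda and Pacati \cite{BMP} treats powers of $\delta$ in much rougher domains, for real scalar equations.

For symmetric systems and $\omega=1$, the estimate is known when $|\frac1p-\frac12|<\frac1{2d}+\kappa$, with $\kappa>0$ depending on the system and the domain; see \cite{GSS}, and \cite{WX} for random coefficients.
This range is sharp for $d=2,3$ \cite{JK}.
For $d\ge4$, the corresponding ranges are known to be sharp for polyharmonic equations of high order \cite{KM,PV,S06}.
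To our knowledge, sharpness for second-order systems has remained open.

We extend the two main theorems of \cite{S20} to all exponents and all $A_p$ weights, make the second one an equivalence, and settle this question of sharpness.
Functions on $\Omega$ are extended by zero.
A \emph{local solution} for $A$ in a ball $B\subset\R^d$ is a function $u\in H^1(B)$ with $u=0$ a.e.\ in $B\setminus\Omega$ and $\dv(A\nabla u)=0$ in $B\cap\Omega$.
Write
\[
\av{h}{p,\omega,B}=\Big(\frac1{\omega(B)}\int_B|h|^p\omega\,dx\Big)^{1/p},\qquad \omega'=\omega^{1-p'},\qquad p'=\frac p{p-1}.
\]
We say that $R(A,p,\omega)$ holds if there is a constant $N$ such that
\begin{equation}\label{R}
\av{\nabla u}{p,\omega,B}\le N\fint_{2B}|\nabla u|
\end{equation}
for every ball $B$ and every local solution $u$ for $A$ in $2B$.

\begin{thm}\label{thm1}
Let $1<p<\infty$, $\omega\in A_p(\R^d)$, and let $A$ be elliptic.
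The following are equivalent.
\begin{enumerate}
\item $W(A,p,\omega)$ holds.
\item Both $R(A,p,\omega)$ and $R(A^*,p',\omega')$ hold.
\end{enumerate}
The constants in either statement are controlled by those in the other, together with $d,m,\mu,p,\Omega$ and the $A_p$ constant of $\omega$.
\end{thm}

If $p=2$ and $\omega\in A_1$, then $\sup_B\omega^{-1}\le C\fint_B\omega^{-1}$, so $R(A^*,2,\omega^{-1})$ follows from Meyers' inequality \eqref{meyers} below.
Thus Theorem \ref{thm1} contains \cite[Theorem 1.1]{S20}.

For an admissible $A$, let $A^{\e,y}(x)=A(x/\e+y)$ and let $\widehat A$ be the homogenized matrix.
A \emph{frozen matrix} of $A$ is a limit of averages $\fint_{B_j}A$ over balls whose radii tend to zero.
If $A$ is continuous, the frozen matrices are its values.
Let $\Lambda(A)$ consist of $\widehat A$ and the frozen matrices.

\begin{thm}\label{thm2}
Let $1<p<\infty$, $\omega\in A_p(\R^d)$, and let $A$ be admissible.
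The following are equivalent.
\begin{enumerate}
\item $W(A^{\e,y},p,\omega)$ holds with a constant independent of $\e>0$ and $y\in\R^d$.
\item $W(\overline A,p,\omega)$ holds for each constant matrix $\overline A\in\Lambda(A)$.
\end{enumerate}
\end{thm}

For powers of the distance the estimate in question is
\begin{equation}\label{dist}
\int_\Omega|\nabla u_\e|^p\,\delta^\sigma\,dx\le C\int_\Omega|f|^p\,\delta^\sigma\,dx\qquad\text{for all $f\in L^\infty(\Omega)$ and $\e>0$}.
\end{equation}
Put $\ell=\lfloor d/2\rfloor$ and $m_d=\binom{d+\ell-2}{\ell-1}$.

\begin{thm}\label{thm3}
Let $d\ge2$, $1<p<\infty$ and $\sigma\in\R$.
The estimate \eqref{dist} holds for every $m$, every symmetric admissible $A$ and every bounded Lipschitz domain in $\R^d$ if and only if
\begin{equation}\label{range}
-1<\sigma<p-1\qquad\text{and}\qquad\Big|\frac{d+\sigma}p-\frac d2\Big|\le\frac12 .
\end{equation}
Outside this range it fails for a constant symmetric matrix with $m\le m_d$.
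\end{thm}

The case $p=2$ is the range of \cite[Theorem 1.3]{S20}, and the case $\sigma=0$ is $|\frac1p-\frac12|\le\frac1{2d}$.
Our examples also show that the range of the $L^p$ Dirichlet problem found in \cite{S06} is sharp for second-order systems; see Remark \ref{rem-D}.

To drop the symmetry, say that $A$ has \emph{angle} $\theta\in[0,\pi/2)$ if
\begin{equation}\label{angle}
\big|\arg\big(A(y)\xi\cdot\overline\xi\,\big)\big|\le\theta\qquad\text{for a.e. $y$ and all }\xi\in\mathbb C^{m\times d}\setminus\{0\}.
\end{equation}
Every elliptic matrix has some such angle, and the symmetric ones are those of angle $0$.

\begin{thm}\label{thm4}
Let $A$ be admissible with angle $\theta$, and let $\gamma=1-2\theta/\pi$.
Then \eqref{dist} holds in every bounded Lipschitz domain, provided that
\begin{equation}\label{range2}
\Big|\frac{1+\sigma}p-\frac12\Big|<\frac\gamma2\qquad\text{and}\qquad\Big|\frac{d+\sigma}p-\frac d2\Big|<\frac\gamma2 .
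\end{equation}
For $p=2$ this means $|\sigma|<\gamma$.
If $p=2$ and $13\gamma\le|\sigma|<1$, then \eqref{dist} fails in a cube for a constant matrix of angle $\theta$ with $m=2$.
\end{thm}

\begin{remark}
For $\theta>0$ and $p=2$, Theorem \ref{thm4} determines the threshold only up to an absolute factor.
We do not know whether it is exactly $\gamma$.
Also, Theorem \ref{thm3} concerns the class of all symmetric systems.
A smaller class may have a larger range, as scalar equations do when $d\ge4$.
\end{remark}

The proof of Theorem \ref{thm1} uses the real-variable method of \cite{CP,S05,S20} twice.
The first application is to the adjoint problem with bounded data.
By duality it yields a local $L^1$ bound for $T_A$, which replaces the $L^{p_0}$ bound, $p_0$ near $2$, used in \cite{S20}.
This is what gives access to the whole class $A_p$.
Theorem \ref{thm2} then follows the two-scale scheme of \cite{S20}.
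The necessity of \eqref{range} starts from the singularity of a polyharmonic function $\phi$ outside a thin cone, a phenomenon known from \cite{MNP,KM,PV}.
We show that this singularity persists for a second-order system in the unknown $U\approx\nabla^{\ell-1}\phi$, obtained by penalizing the curl of $U$.

Section \ref{s-real} contains the real-variable lemma, and Section \ref{s-char} the proof of Theorem \ref{thm1}.
Theorem \ref{thm2} is proved in Sections \ref{s-small} and \ref{s-large}.
Section \ref{s-power} gives the positive results for powers of $\delta$, and Section \ref{s-cone} constructs the singular solutions.
The proofs of Theorems \ref{thm3} and \ref{thm4} are completed in Section \ref{s-end}.

Constants $C,c$ may depend on the data in the statement being proved, but never on $\e$, $y$, a ball or a solution.
We write $\fint_E$ for the Lebesgue average, $\inf$ for the essential infimum, and $\M$ for the uncentered Hardy--Littlewood maximal operator.

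\section{A real-variable lemma for $A_p$ weights}\label{s-real}

We use the following properties of a weight $\omega\in A_p$; see \cite{Du}.
It is doubling, it belongs to $A_s$ for some $1<s<p$, and $\omega'\in A_{p'}$.
The operator $\M$ is bounded on $L^p(\omega)$, and $\fint_B|h|\le C\av{h}{p,\omega,B}$.
There is $a>0$ such that
\begin{equation}\label{Ainf}
\omega(E)\le C\big(|E|/|Q|\big)^a\,\omega(Q)\qquad\text{whenever $Q$ is a cube and $E\subset Q$}.
\end{equation}

The next lemma is a variant of \cite[Theorem 2.1]{S20} with $p_0=1$.
We include the proof because we assume only that $F$ is integrable.

\begin{lemma}\label{real}
Let $1<p<q<\infty$, $\omega\in A_q$ and $k,N\ge1$.
There are $\eta,C>0$, depending only on $d,p,q,k,N$ and the $A_q$ constant of $\omega$, with the following property.
Let $F,G\ge0$ on a ball $2B_0$, with $F\in L^1(2B_0)$.
Suppose that for each ball $B$ with $kB\subset2B_0$ there are $F_B,R_B\ge0$ such that $F\le F_B+R_B$ on $B$ and
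\begin{equation}\label{real-h}
\fint_BF_B\le\eta\fint_{kB}F+\inf_BG,\qquad \av{R_B}{q,\omega,B}\le N\Big(\fint_{kB}F+\inf_BG\Big).
\end{equation}
Then
\begin{equation}\label{real-c}
\av{F}{p,\omega,B_0}\le C\fint_{2B_0}F+C\av{G}{p,\omega,2B_0}.
\end{equation}
\end{lemma}

\begin{proof}
It suffices to estimate $F$ on a cube $Q_0$ with $3Q_0\subset2B_0$ and $|Q_0|\approx|B_0|$.
For a dyadic subcube $Q$, let $B_Q$ be the ball circumscribed about $3Q$.
Fix $j=j(d,k)$ so that $kB_Q\subset3\widetilde Q$, where $\widetilde Q$ is the $j$th ancestor of $Q$.
Let $E(t)$ be the union of the dyadic subcubes with $\fint_{3Q}F>t$, and put $t_0=2^{jd}\fint_{3Q_0}F$.

Let $t>t_0$, let $Q$ be a maximal such cube, and write $B=B_Q$.
The generation of $Q$ exceeds $j$, and maximality gives $\fint_{kB}F\le Ct$.
Maximality also gives $\M(F1_B)>cKt$ on $Q\cap E(Kt)$ for every $K\ge1$.
Suppose that $\eta\le1$ and $\inf_QG\le\eta t$.
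Then $\fint_BF_B\le C\eta t$ and $\av{R_B}{q,\omega,B}\le CNt$.
Use the weak $(1,1)$ inequality and \eqref{Ainf} for $F_B1_B$, and the bound for $\M$ on $L^q(\omega)$ for $R_B1_B$.
The result is
\[
\omega(Q\cap E(Kt))\le C\big(\eta^a+N^qK^{-q}\big)\,\omega(Q).
\]
Since $q>p$, we can choose $K$ and then $\eta$ so that the right side is at most $\frac12K^{-p}\omega(Q)$.
Summing over $Q$ gives
\[
\omega(E(Kt))\le\tfrac12K^{-p}\,\omega(E(t))+\omega\{x\in Q_0:G(x)>\eta t\},\qquad t>t_0.
\]
Multiply by $t^{p-1}$ and integrate over $(t_0,t_1)$.
Absorb the first term on the right, and let $t_1\to\infty$.
Since $\{F>t\}\cap Q_0\subset E(t)$ up to a null set, we get $\int_{Q_0}F^p\omega\le Ct_0^p\,\omega(Q_0)+C\int_{Q_0}G^p\omega$.
\end{proof}

\section{Weighted estimates for bounded measurable coefficients}\label{s-char}

In this section we prove Theorem \ref{thm1}.
Since $\Omega$ is bounded and Lipschitz,
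\begin{equation}\label{density}
|B(x,r)\setminus\Omega|\ge cr^d\qquad\text{for all $x\notin\Omega$ and $r>0$}.
\end{equation}
The Caccioppoli and Sobolev--Poincar\'e inequalities and Gehring's lemma therefore give Meyers' inequality \cite{Gi}: for some $q_0>2$, every local solution in $2B$ satisfies
\begin{equation}\label{meyers}
\Big(\fint_B|\nabla u|^{q_0}\Big)^{1/q_0}\le C\fint_{2B}|\nabla u|.
\end{equation}

\begin{remark}\label{cover}
Covering a ball by smaller ones and using \eqref{meyers} and doubling gives three reductions.
First, to prove \eqref{R} it suffices to bound its left side by $C(\fint_{kB}|\nabla u|^2)^{1/2}$ for local solutions in $kB$, with any fixed $k$.
Second, \eqref{R} for radii up to $\rho$ implies \eqref{R} for radii up to $L\rho$, with a constant depending on $L$.
Third, it suffices to consider small balls that are either centered on $\partial\Omega$ or satisfy $4B\subset\Omega$.
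Balls of radius larger than $\operatorname{diam}\Omega$ play no role, since a local solution in a ball containing $\overline\Omega$ is zero.
\end{remark}

For $f,g\in L^2(\Omega)$ we have $\int T_Af\cdot g=\int f\cdot T_{A^*}g$.
Hence, for any weight that is positive and finite a.e.,
\begin{equation}\label{dual}
W(A,p,\omega)\iff W(A^*,p',\omega').
\end{equation}

\begin{lemma}\label{improve}
If $\omega\in A_p$, then $R(A,p,\omega)$ implies $R(A,q,\omega)$ for some $q>p$.
\end{lemma}

\begin{proof}
Choose $s<p$ with $\omega\in A_s$.
By \eqref{R}, $\av{\nabla u}{p,\omega,B}\le C\av{\nabla u}{s,\omega,2B}$ whenever $u$ is a local solution in $2B$.
Gehring's lemma for the doubling measure $\omega\,dx$ \cite[Chapter 3]{BB} gives $q>p$ such that $\av{\nabla u}{q,\omega,B}\le C\av{\nabla u}{p,\omega,2B}$ for local solutions in $4B$.
Now apply \eqref{R} once more, and then Remark \ref{cover}.
\end{proof}

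\begin{lemma}\label{L1}
Suppose that $\omega\in A_p$ and that $R(A^*,p',\omega')$ holds.
For each $f\in L^\infty(\Omega)$ there is $G\ge0$ with $\|G\|_{L^p(\omega)}\le C\|f\|_{L^p(\omega)}$ and
\begin{equation}\label{L1-0}
\fint_B|T_A(f1_B)|\le\inf_BG\qquad\text{for every ball $B$}.
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{improve}, $R(A^*,q_2,\omega')$ holds for some $q_2>p'$.
Fix $q_1\in(p',q_2)$.
Let $B_0$ be a ball and $|g|\le1_{B_0}$.
Put
\[
F=|T_{A^*}g|,\qquad F_B=|T_{A^*}(g1_{2B})|,\qquad R_B=|T_{A^*}(g-g1_{2B})|.
\]
The energy estimate gives $\fint_{2B}F_B\le C$ and $\fint_{2B_0}F\le C$.
As $R_B$ is the modulus of the gradient of a local solution in $2B$,
\[
\av{R_B}{q_2,\omega',B}\le C\fint_{2B}R_B\le C\fint_{2B}F+C.
\]
Lemma \ref{real}, with constant $G$, yields $\av{T_{A^*}g}{q_1,\omega',B_0}\le C$.

Let $s=q_1'<p$.
By duality and H\"older's inequality for the measure $\omega'dx$, every ball $B$ satisfies
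\[
\int_B|T_A(f1_B)|=\sup_{|g|\le1_B}\Big|\int_Bf\cdot T_{A^*}g\Big|\le C\,\omega'(B)\,\av{f/\omega'}{s,\omega',B}.
\]
Define $h(x)=\sup_{B\ni x}\av{f/\omega'}{s,\omega',B}$ and $G=C\M(h\omega')$.
The right side above is at most $C\int_Bh\omega'$, which proves \eqref{L1-0}.
The maximal operator of the doubling measure $\omega'dx$ is bounded on $L^{p/s}(\omega')$, and $(\omega')^{1-p}=\omega$.
Hence
\[
\|G\|_{L^p(\omega)}\le C\|h\omega'\|_{L^p(\omega)}=C\|h\|_{L^p(\omega')}\le C\|f/\omega'\|_{L^p(\omega')}=C\|f\|_{L^p(\omega)}.\qedhere
\]
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm1}]
Assume (2).
Take $q>p$ from Lemma \ref{improve} and $G$ from Lemma \ref{L1}, and put
\[
F=|T_Af|,\qquad F_B=|T_A(f1_{2B})|,\qquad R_B=|T_A(f-f1_{2B})|.
\]
Then $\fint_{2B}F_B\le\inf_BG$ and
\[
\av{R_B}{q,\omega,B}\le C\fint_{2B}R_B\le C\Big(\fint_{2B}F+\inf_BG\Big).
\]
Apply Lemma \ref{real}, with $2^dG$ in place of $G$, on a ball $B_0\supset\Omega$.
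By \eqref{L1-0}, $\fint_{2B_0}F\le\inf_{2B_0}G$.
Thus $\av{F}{p,\omega,B_0}\le C\av{G}{p,\omega,2B_0}$, and (1) follows.

Assume (1).
By \eqref{dual} it suffices to prove $R(A,p,\omega)$.
Let $u$ be a local solution in $4B$, where $B$ has radius $r$.
Let $g$ be bounded and supported in $B\cap\Omega$, and let $v\in H^1_0(\Omega)$ have gradient $T_{A^*}g$.
Let $\bar u,\bar v$ be the averages of $u,v$ over $4B$ if $3B\subset\Omega$, and zero otherwise.
By \eqref{density}, Poincar\'e's inequality on $4B$ applies to $u-\bar u$ and $v-\bar v$ in both cases.

Choose $\zeta\in C_0^\infty(3B)$ with $\zeta=1$ on $2B$ and $|\nabla\zeta|\le C/r$.
Test the equation for $v$ with $\zeta(u-\bar u)$, and the equation for $u$ with $\zeta(v-\bar v)$.
This gives
\begin{equation}\label{green}
\int g\cdot\nabla u=\int A\nabla u\cdot\big((v-\bar v)\otimes\nabla\zeta\big)-\int A\big((u-\bar u)\otimes\nabla\zeta\big)\cdot\nabla v .
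\end{equation}
Cover $3B\setminus2B$ by boundedly many balls $B'$ of radius $r/4$ centered in that set.
In each $2B'$, $v$ is a local solution for $A^*$.
By \eqref{meyers} and Poincar\'e's inequality on $B'$ and on $4B$,
\[
\Big(\fint_{B'}|\nabla v|^2+r^{-2}|v-\bar v|^2\Big)^{1/2}\le C\fint_{4B}\big(|\nabla v|+r^{-1}|v-\bar v|\big)\le C\fint_{4B}|\nabla v|.
\]
Inserting this in \eqref{green} and using \eqref{dual}, we find
\[
\Big|\int g\cdot\nabla u\Big|\le C\Big(\fint_{4B}|\nabla u|^2\Big)^{1/2}\int_{4B}|\nabla v|
\le C\Big(\fint_{4B}|\nabla u|^2\Big)^{1/2}\omega(4B)^{1/p}\|g\|_{L^{p'}(\omega')}.
\]
Taking the supremum over $g$ and using Remark \ref{cover} proves \eqref{R}.
\end{proof}

\section{Weighted $L^p$ estimates below the scale $\e$}\label{s-small}

In this section and the next, $A$ is admissible and $\omega\in A_p$.
Except in the necessity part of the proof of Theorem \ref{thm2}, we assume its condition (2).
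The set $\Lambda(A)$ is compact, and its elements are uniformly elliptic.

\begin{lemma}\label{uniform}
There is $q>p$ such that $R(\overline A,q,\omega)$ holds with one constant for all $\overline A\in\Lambda(A)$.
\end{lemma}

\begin{proof}
By truncation, \eqref{W} extends to $f\in L^2\cap L^p(\omega)$.
If $A_1\in\Lambda(A)$ and $A_2$ is close to $A_1$, the series
\[
T_{A_2}f=\sum_{n\ge0}\big(T_{A_1}(A_2-A_1)\big)^nT_{A_1}f
\]
converges in both $L^2$ and $L^p(\omega)$.
The constant in $W(\overline A,p,\omega)$ is therefore locally bounded, hence bounded on $\Lambda(A)$.
Apply Theorem \ref{thm1} and Lemma \ref{improve}.
\end{proof}

Let $u$ be a local solution for $A^{\e,y}$ in $4B$, and let $\overline A\in\Lambda(A)$.
Put $D=2B\cap\Omega$.
The \emph{$\overline A$-replacement} of $u$ in $2B$ is the function $v\in u+H^1_0(D)$ with $\dv(\overline A\nabla v)=0$ in $D$.
It is a local solution for $\overline A$ in $2B$.
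Since $D$ also satisfies \eqref{density}, the global form of Meyers' inequality applies to $v-u$.
After decreasing $q_0>2$, it gives
\begin{equation}\label{repl}
\Big(\fint_{2B}|\nabla u|^{q_0}+|\nabla v|^{q_0}\Big)^{1/q_0}\le C\fint_{4B}|\nabla u|.
\end{equation}
By Lemma \ref{uniform},
\begin{equation}\label{repl2}
\av{\nabla v}{q,\omega,B}\le C\fint_{4B}|\nabla u|.
\end{equation}

\begin{lemma}\label{small}
For each $L\ge1$, local solutions for $A^{\e,y}$ satisfy \eqref{R} on all balls of radius at most $L\e$, with a constant independent of $\e$ and $y$.
\end{lemma}

\begin{proof}
Let $1/s=1/2-1/q_0$.
Since $A$ is bounded and in VMO, the definition of the frozen matrices gives
\[
\lim_{t\to0}\ \sup_{z\in\R^d}\ \min_{\overline A\in\Lambda(A)}\fint_{B(z,t)}|A-\overline A|^s=0 .
\]
The energy estimate, H\"older's inequality and \eqref{repl} show that the $\overline A$-replacement satisfies
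\[
\fint_{2B}|\nabla(u-v)|\le C\Big(\fint_{2B}|A^{\e,y}-\overline A|^s\Big)^{1/s}\fint_{4B}|\nabla u|.
\]
Take $F=|\nabla u|$, $F_B=|\nabla(u-v)|$, $R_B=|\nabla v|$, $G=0$ and $k=4$ in Lemma \ref{real}.
The constant in \eqref{repl2} determines $N$, and hence $\eta$.
For a suitable $\overline A$, the first condition in \eqref{real-h} holds whenever the radius of $B$ is at most $c\e$, with $c$ small.
This proves \eqref{R} for radii up to $c\e$, and Remark \ref{cover} extends it to radii up to $L\e$.
\end{proof}

\section{Weighted $L^p$ estimates above the scale $\e$}\label{s-large}

We recall some facts from periodic homogenization \cite{Sbook}.
The corrector $\chi$ is periodic and lies in $H^1_{\rm loc}$.
The field $b=A(I+\nabla\chi)-\widehat A$ has the form $b_{ij}=\partial_k\phi_{kij}$, where $\phi$ is periodic, lies in $H^1_{\rm loc}$, and satisfies $\phi_{kij}=-\phi_{ikj}$.
Also $\widehat{A^*}=(\widehat A)^*$, and $T_{A^{\e,0}}f\to T_{\widehat A}f$ weakly in $L^2$ as $\e\to0$.
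We write $h^\e(x)=h(x/\e+y)$.
The following approximation lemma is standard.

\begin{lemma}\label{approx}
Let $B$ have radius $r\ge\e$, let $u$ be a local solution for $A^\e$ in $4B$, and let $v$ be its $\widehat A$-replacement in $2B$.
There is a function $\psi$ with $|\psi|\le|\nabla v|$ such that, for some fixed $\kappa>0$,
\[
\fint_{2B}\big|\nabla u-\nabla v-(\nabla\chi)^\e\psi\big|\le C\Big(\frac\e r\Big)^\kappa\fint_{4B}|\nabla u|.
\]
\end{lemma}

\begin{proof}
Rescale so that $r=1$, and normalize $\fint_{4B}|\nabla u|=1$.
For $0<t\le1$, choose $\zeta\in C_0^\infty(D)$ with $0\le\zeta\le1$ and $|\nabla\zeta|\le C/t$, equal to $0$ where $\dist(x,\partial D)<t$ and to $1$ where $\dist(x,\partial D)>2t$.
Put $\psi=\zeta\nabla v$.
The set $D\cap\{\zeta\ne1\}$ has measure at most $Ct$.
By \eqref{repl} and interior estimates,
\[
\|\nabla v-\psi\|_{L^2(D)}\le Ct^{1/2-1/q_0},\qquad\|\nabla\psi\|_\infty\le Ct^{-1-d/2}.
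\]
The function $w=u-v-\e\chi^\e\psi$ lies in $H^1_0(D)$ and solves
\[
-\dv(A^\e\nabla w)=\dv\big\{(A^\e-\widehat A)(\nabla v-\psi)+b^\e\psi+\e A^\e\chi^\e\nabla\psi\big\}.
\]
The antisymmetry of $\phi$ gives $\partial_i(b^\e_{ij}\psi_j)=-\e\,\partial_i(\phi^\e_{kij}\partial_k\psi_j)$.
Since $\chi^\e$ and $\phi^\e$ are bounded in $L^2(2B)$, the energy estimate yields
\[
\|\nabla w\|_{L^2(D)}+\e\|\chi^\e\nabla\psi\|_{L^2(D)}\le C\big(t^{1/2-1/q_0}+\e t^{-1-d/2}\big).
\]
Take $t=\e^{1/(d+2)}$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm2}]
Assume (2).
By \eqref{dual}, it also holds for $(A^*,p',\omega')$.
By Theorem \ref{thm1}, it therefore suffices to prove $R(A^{\e,y},p,\omega)$ with a uniform constant.
Let $\rho=L\e$, where $L\ge1$ will be chosen.
In view of Lemma \ref{small} and Remark \ref{cover}, we may assume that $B_0$ has radius at least $\rho$ and that $u$ is a local solution in $8B_0$.

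We apply Lemma \ref{real} on the ball $2B_0$, with $k=13$, $G=0$ and
\[
F(x)=\fint_{B(x,\rho)}|\nabla u|.
\]
Let $B$ have radius $r$, with $13B\subset4B_0$.
Suppose first that $r\le\rho$.
If $x\in B$ and $z\in B(x,\rho)$, then $|2B\cap B(z,\rho)|\ge c|B|$.
Fubini's theorem gives $\sup_BF\le C\fint_{2B}F$, so we may take $F_B=0$ and $R_B=F$.

Suppose next that $r>\rho$.
Apply Lemma \ref{approx} to $3B$, and let $E=\nabla u-\nabla v-(\nabla\chi)^\e\psi$.
For $x\in B$ put
\[
F_B(x)=\fint_{B(x,\rho)}|E|,\qquad R_B(x)=\fint_{B(x,\rho)}\big(1+|(\nabla\chi)^\e|\big)|\nabla v| .
\]
Since $\int_{12B}|\nabla u|\le\int_{13B}F$, we have $\fint_BF_B\le CL^{-\kappa}\fint_{13B}F$.
Since $\rho\ge\e$, the Cauchy inequality and \eqref{meyers} for $v$ give
\[
R_B(x)\le C\Big(\fint_{B(x,\rho)}|\nabla v|^2\Big)^{1/2}\le C\M\big(|\nabla v|1_{3B}\big)(x).
\]
Hence, by \eqref{repl2}, $\av{R_B}{q,\omega,B}\le C\av{\nabla v}{q,\omega,3B}\le C\fint_{13B}F$.
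None of these constants depends on $L$.
For $L$ large, Lemma \ref{real} therefore gives
\begin{equation}\label{large}
\av{F}{p,\omega,2B_0}\le C\fint_{4B_0}F\le C\fint_{5B_0}|\nabla u|.
\end{equation}
Cover $B_0$ by balls $B'\subset2B_0$ of radius $\rho/4$ with bounded overlap.
For $x\in B'$ we have $2B'\subset B(x,\rho)$, so Lemma \ref{small} gives $\int_{B'}|\nabla u|^p\omega\le C\int_{B'}F^p\omega$.
Summing, and using \eqref{large} and Remark \ref{cover}, proves (1).

Conversely, assume (1).
The left side of \eqref{W} is lower semicontinuous under weak convergence in $L^2$.
Letting $\e\to0$ gives $W(\widehat A,p,\omega)$.
Now let $\overline A=\lim_j\fint_{B(y_j,r_j)}A$ with $r_j\to0$.
Choose $r_*$ with $\Omega\subset B(0,r_*)$, and put $A_j=A^{\e_j,y_j}$ with $\e_j=r_*/r_j$.
The VMO condition gives $A_j\to\overline A$ in $L^1(\Omega)$.
Hence
\[
\|T_{A_j}f-T_{\overline A}f\|_{L^2}\le C\|(A_j-\overline A)T_{\overline A}f\|_{L^2}\to0,
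\]
and $W(\overline A,p,\omega)$ follows.
\end{proof}

\section{Powers of the distance to the boundary}\label{s-power}

We now prove the positive parts of Theorems \ref{thm3} and \ref{thm4}.
For $\theta=0$, the next lemma is a form of the regularity obtained by Savar\'e \cite{Sa} from one-sided translations.
To handle $\theta>0$ we use a one-sided fractional difference.

\begin{lemma}\label{layer}
Let $A$ be constant and elliptic, with angle $\theta$, and let $\gamma=1-2\theta/\pi$.
Let $B$ be centered on $\partial\Omega$ with small radius $r$, and let $u$ be a local solution in $4B$.
Then, for $t>0$,
\[
\int_{2B\cap\{\delta<t\}}|\nabla u|^2\le C\Big(\frac tr\Big)^\gamma\int_{4B}|\nabla u|^2 .
\]
\end{lemma}

\begin{proof}
Rescale so that $r=1$, and normalize $\|\nabla u\|_{L^2(4B)}=1$.
Near $4B$, $\Omega$ coincides with a graph domain $D=\{x_d>\psi(x')\}$ in suitable coordinates.
Let $v=\zeta u$, where $\zeta\in C_0^\infty(3B)$ equals $1$ on $2B$.
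Then $v\in H^1_0(D)$ and $-\dv(A\nabla v)=h$ in $D$, with $\|v\|_{H^1}+\|h\|_{L^2}\le C$.

The function $\Theta(z)=\big(tz/(1+tz)\big)^\gamma$ is bounded and holomorphic for $\operatorname{Re}z>0$.
Define $w$ by $\widehat w(\xi)=\Theta(i\xi_d)\widehat v(\xi)$, where $\widehat v(\xi)=\int e^{-ix\cdot\xi}v\,dx$.
By the Paley--Wiener theorem on each vertical line, $w$ vanishes below the graph.
Thus $w\in H^1_0(D)$.
Moreover $\|w\|_{L^2}\le t^\gamma\|v\|_{H^1}$, because $|\Theta(i\xi_d)|\le|t\xi_d|^\gamma$.
Testing the equation with $w$ gives
\begin{equation}\label{test}
\operatorname{Re}\int\overline{\Theta(i\xi_d)}\;A\widehat{\nabla v}\cdot\overline{\widehat{\nabla v}}\,d\xi\le Ct^\gamma .
\end{equation}
We have $|\arg\Theta(i\xi_d)|=\gamma(\frac\pi2-\arctan|t\xi_d|)$ and $\theta+\gamma\frac\pi2=\frac\pi2$.
By \eqref{angle}, the real part of the integrand in \eqref{test} is at least
\[
\mu|\Theta(i\xi_d)|\sin\big(\gamma\arctan|t\xi_d|\big)|\widehat{\nabla v}|^2\ge c\min(1,|t\xi_d|)^2|\widehat{\nabla v}|^2 .
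\]
Therefore $\|\nabla v-\nabla v(\cdot-te_d)\|_{L^2}^2\le Ct^\gamma$.
The translate vanishes on $\{\psi<x_d<\psi+t\}$, and $\delta\approx x_d-\psi(x')$ in $2B\cap\Omega$.
The lemma follows.
\end{proof}

\begin{lemma}\label{positive}
Let $A$ be admissible with angle $\theta$.
Then \eqref{dist} holds under \eqref{range2}.
If $\theta=0$, it holds under \eqref{range}.
\end{lemma}

\begin{proof}
In both cases $-1<\sigma<p-1$, so $\delta^\sigma\in A_p(\R^d)$.
Condition \eqref{angle} passes to adjoints, averages and limits.
It also passes to $\widehat A$, because for complex $\xi$
\[
\widehat A\xi\cdot\overline\xi=\int_{[0,1]^d}A(\xi+\nabla\chi\,\xi)\cdot\overline{(\xi+\nabla\chi\,\xi)}.
\]
By Theorem \ref{thm2} we may thus assume that $A$ is constant.
The ranges \eqref{range} and \eqref{range2} are invariant under the duality $(p,\sigma)\mapsto(p',-\sigma/(p-1))$.
By Theorem \ref{thm1}, it remains only to prove $R(A,p,\delta^\sigma)$.

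If $4B\subset\Omega$, then $\delta$ is comparable to a constant on $B$, and \eqref{R} follows from the interior gradient bound.
Let $B$ be a small ball centered on $\partial\Omega$, rescaled to radius $1$.
Let $u$ be a local solution in $kB$ with $\|\nabla u\|_{L^2(kB)}=1$, where $k$ is large in terms of the Lipschitz character of $\Omega$.
We must show that $\int_B|\nabla u|^p\delta^\sigma\le C$.

For dyadic $t\le1$ let $\Sigma_t=B\cap\Omega\cap\{t/2\le\delta<t\}$.
Then $|\Sigma_t|\le Ct$.
Lemma \ref{layer} and interior estimates give
\[
\|\nabla u\|_{L^2(\Sigma_t)}\le Ct^{\gamma/2},\qquad\|\nabla u\|_{L^\infty(\Sigma_t)}\le Ct^{(\gamma-d)/2}.
\]
Let $n=1$ if $p\le2$, and $n=d$ if $p>2$.
By H\"older's inequality,
\[
\Big(\int_{\Sigma_t}|\nabla u|^p\delta^\sigma\Big)^{1/p}\le Ct^{\frac\gamma2+\frac{n+\sigma}p-\frac n2}.
\]
Under \eqref{range2} the exponent is positive, and we can sum over $t$.
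It is also positive under \eqref{range} with $\gamma=1$, unless $p>2$ and $d+\sigma=p(d-1)/2$.

For this endpoint we use the solvability of the regularity problem for constant symmetric systems \cite{DKV,Gao}; see also \cite{KS}.
It states that, in a bounded Lipschitz domain $D$ with connected boundary, the nontangential maximal function of a solution satisfies
\[
\|(\nabla u)^*\|_{L^q(\partial D)}\le C\|\nabla_{\rm tan}u\|_{L^q(\partial D)}
\]
for all $q\ge2$ sufficiently close to $2$, in terms of $d,m,\mu$ and the Lipschitz character of $D$.
Fix such a $q\in(2,q_0]$.
Apply this in $D=\{|x'|<s,\ 0<x_d-\psi(x')<s\}$, where $s\approx1$ and $2B\cap\Omega\subset D\subset\frac k2B$.
By \eqref{meyers} and Fubini's theorem, $s$ can be chosen so that the right side is at most $C$.
It follows that $|\nabla u|\le C\delta^{-(d-1)/q}$ in $B\cap\Omega$.
Hence
\[
\int_{\Sigma_t}|\nabla u|^p\delta^\sigma\le Ct^{1+\sigma-(p-2)(d-1)/q}.
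\]
The exponent is positive, since $1+\sigma=(p-2)(d-1)/2$ and $q>2$.
\end{proof}

\section{Singular solutions in Lipschitz cones}\label{s-cone}

Let $S$ be the unit sphere, $r=|x|$, and
\[
K_M=\{x\in\R^d:x_d\le-M|x'|\},\qquad G_M=S\setminus K_M .
\]
In this section functions are complex-valued.
Our goal is the following result.

\begin{thm}\label{cone}
Let $d\ge2$ and $\kappa>0$.
There are $M>0$, a real, constant, symmetric elliptic matrix $A$ with $m=m_d$, a number $\lambda\in\mathbb C$ with
\[
\Big|\lambda-\frac{3-d}2\Big|<\kappa,
\]
and a nonzero $\Phi\in H^1_0(G_M;\mathbb C^m)$, such that $U=r^\lambda\Phi(x/r)$ solves $\dv(A\nabla U)=0$ in $\R^d\setminus K_M$.
\end{thm}

For a homogeneous constant coefficient operator $P$ of order $j$, define $P_\lambda$ on $S$ by $P(r^\lambda\varphi)=r^{\lambda-j}P_\lambda\varphi$.
It is a polynomial in $\lambda$, and $P_\lambda-P_{\lambda'}$ has order less than $j$.
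By Rellich's theorem, such a difference is compact from $H^{i+j}(S)$ to $H^i(S)$.
Let $(\cdot,\cdot)$ be the inner product of $L^2(S)$.
The derivatives of a function homogeneous of degree $1-d$ have mean zero on $S$, so
\begin{equation}\label{parts}
\big((\partial_i)_\lambda\varphi,\psi\big)=-\big(\varphi,(\partial_i)_{1-d-\bar\lambda}\psi\big).
\end{equation}
We identify bounded sesquilinear forms with the operators they define.
We shall twice use a weak form of Rouch\'e's theorem for operators.

\begin{lemma}\label{rouche}
Let $F(\lambda)$ be an entire family of Fredholm operators, invertible at some point but not at $\lambda_0$.
Let $F_j$ be entire families converging to $F$ in norm, locally uniformly.
Then every neighborhood of $\lambda_0$ contains, for all large $j$, a point where $F_j$ is not invertible.
\end{lemma}

\begin{proof}
By the analytic Fredholm theorem, $F$ is invertible on every small circle about $\lambda_0$.
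On such a circle $F_j^{-1}$ is uniformly bounded for large $j$.
Suppose that infinitely many $F_j$ were invertible in the whole disc.
The maximum principle would then bound $F_j(\lambda_0)^{-1}$ uniformly, and $F(\lambda_0)$ would be invertible.
\end{proof}

Recall that $\ell=\lfloor d/2\rfloor$.
For $\varphi,\psi\in H^\ell(S)$ put
\[
\mathfrak p_\nu(\varphi,\psi)=\big(\nabla^\ell_\nu\varphi,\nabla^\ell_{2\ell-d-\bar\nu}\psi\big).
\]
By \eqref{parts}, this is the weak form of $(-1)^\ell(\Delta^\ell)_\nu$.
The next lemma is of the type proved in \cite{MNP,KM,PV}.
We give a direct proof.

\begin{lemma}\label{poly}
Let $\nu_0=\ell-\frac{d-1}2$ and $\kappa>0$.
For all large $M$ there is $\nu$ with $|\nu-\nu_0|<\kappa$ such that $\mathfrak p_\nu$ has a nontrivial kernel on $H^\ell_0(G_M)$.
\end{lemma}

\begin{proof}
Let $V$ be the closure of $C_0^\infty(S\setminus\{-e_d\})$ in $H^\ell(S)$.
We first find a nonzero $\varphi_0\in V$ with $\mathfrak p_{\nu_0}(\varphi_0,\psi)=0$ for all $\psi\in V$.
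If $d$ is odd, then $\nu_0=0$ and $\dim S=2\ell$.
Points have zero $H^\ell$ capacity, so $\varphi_0=1$ will do.

If $d$ is even, then $\nu_0=\frac12$ and $\dim S=2\ell-1$.
Take $\varphi_0=(1+x_d)^{1/2}$.
Near $-e_d$ its derivatives of order $j$ are $O(|x'|^{1-j})$, so cutting off near that point shows that $\varphi_0\in V$.
The real part of the identity $\int_0^\infty s^{-1/2}\log(1+z/s)\,ds=2\pi\sqrt z$, with $z=x_d+i|x'|$, reads
\[
\int_0^\infty s^{-1/2}\log\frac{|x+se_d|}s\,ds=\pi\sqrt{2(r+x_d)}=\pi\sqrt2\,r^{1/2}\varphi_0 .
\]
Since $\Delta^{d/2}\log|x|=0$ for $x\ne0$, we get $\Delta^\ell(r^{1/2}\varphi_0)=0$ off the negative $x_d$-axis, as required.

Now let $\nu_*=\ell-\frac d2+i$.
Then $\mathfrak p_{\nu_*}(\varphi,\varphi)=\|\nabla^\ell_{\nu_*}\varphi\|^2_{L^2(S)}$, and this controls $\|\varphi\|^2_{H^\ell}$ up to a compact term.
It vanishes only for $\varphi=0$, since a nonzero polynomial cannot be homogeneous of nonreal degree.
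Thus $\mathfrak p_{\nu_*}$ is an equivalent inner product on $V$.
With respect to it, $\mathfrak p_\nu$ is represented by $I+C(\nu)$, where $C(\nu)$ is a polynomial with compact coefficients and $C(\nu_*)=0$.

The orthogonal projections $Q_M$ of $V$ onto $H^\ell_0(G_M)$ converge strongly to $I$ as $M\to\infty$.
Hence $I+Q_MC(\nu)Q_M\to I+C(\nu)$ in norm, locally uniformly.
By Lemma \ref{rouche} and the Fredholm alternative, $I+Q_MC(\nu)Q_M$ has a nontrivial kernel for some $\nu$ near $\nu_0$.
This kernel lies in $H^\ell_0(G_M)$ and is the kernel of $\mathfrak p_\nu$ there.
\end{proof}

Since $\nu_0-(\ell-1)=\frac{3-d}2$, Lemma \ref{poly} proves Theorem \ref{cone} when $\ell=1$.
From now on let $\ell\ge2$, and fix $M$.
We consider fields $U=(U_I)$, $I\in\{1,\dots,d\}^{\ell-1}$, with values in the symmetric tensors of order $\ell-1$.
This space has dimension $m_d$.
Define the curl of $U$ by
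\[
\cC U=\big(\partial_iU_{jI'}-\partial_jU_{iI'}\big)_{i,j,I'},\qquad I'\in\{1,\dots,d\}^{\ell-2}.
\]
For $\tau>0$, let $A_\tau$ be the real, constant, symmetric elliptic matrix with quadratic form
\begin{equation}\label{penal}
A_\tau\nabla U\cdot\nabla U=|\nabla U|^2+\tau^{-2}|\cC U|^2 .
\end{equation}
Let $X=H^\ell_0(G_M)$, and let $H$ be the space of symmetric tensor fields in $H^1_0(G_M)$.
Define $J_\lambda=\nabla^{\ell-1}_{\lambda+\ell-1}:X\to H$.
Then
\begin{equation}\label{J}
\cC_\lambda J_\lambda=0,\qquad\nabla_\lambda J_\lambda=\nabla^\ell_{\lambda+\ell-1},\qquad\|\varphi\|_{X}\le C_\lambda\|\nabla_\lambda J_\lambda\varphi\|_{L^2(S)}.
\end{equation}
The last estimate is Poincar\'e's inequality in the shell $1<r<2$, on an open part of which $r^{\lambda+\ell-1}\varphi$ vanishes.

The next lemma says that a field with small curl is close to the range of $J_\lambda$.
Its proof uses operators of Sobolev--Bogovski\u{\i} type.

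\begin{lemma}\label{closed}
Let $\operatorname{Re}\lambda=1-\frac d2$.
For each $\Phi\in H$ there is $\varphi\in X$ with
\[
\|\Phi-J_\lambda\varphi\|_H\le C_\lambda\|\cC_\lambda\Phi\|_{L^2(S)}.
\]
\end{lemma}

\begin{proof}
Let $h$ be smooth away from $0$, homogeneous of degree $-d$ and supported in $\{y_d\ge2M|y'|\}$, with $\int_Sh=1$.
Then $\dv(yh(y))$ is the Dirac mass at $0$.
For locally integrable $w$ vanishing on $K_M$, set
\[
\cI_iw(x)=\int y_ih(y)\,w(x-y)\,dy .
\]
Only the points with $|y|\le C|x|$ contribute, so there is no problem of convergence at infinity.
Since $K_M$ is a convex cone containing $-\operatorname{supp}h$, the function $\cI_iw$ also vanishes on $K_M$.
The operators $\cI_i$ commute with each other and with derivatives, and $\sum_i\partial_i\cI_i$ is the identity.

Suppose that $w$ is homogeneous of a degree with real part greater than $-d$.
Then $\cI_iw$ is homogeneous of one degree more, and
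\begin{equation}\label{gain}
\|\cI_iw\|_{H^{j+1}(S)}\le C\|w\|_{H^j(S)},\qquad j\ge0.
\end{equation}
Indeed, the part of $w$ near the origin is integrable and contributes a function that is smooth near $S$.
To the remaining part we apply the $L^2$ bound for the Calder\'on--Zygmund operators $\nabla\cI_i$.

Let $U=r^\lambda\Phi$.
Both $U$ and $\nabla U$ are locally integrable in $\R^d$, and $U\in W^{1,1}_{\rm loc}(\R^d)$.
Write $\cI_I=\cI_{i_1}\cdots\cI_{i_{\ell-1}}$ and $\partial_I=\partial_{i_1}\cdots\partial_{i_{\ell-1}}$, and put $\phi=\sum_I\cI_IU_I$.
By \eqref{gain}, $\phi=r^{\lambda+\ell-1}\varphi$ with $\varphi\in H^\ell(S)$.
As $\varphi$ vanishes outside $G_M$, it lies in $X$.
For each index $L$ of length $\ell-1$,
\[
\partial_L\phi-U_L=\sum_I\cI_I\big(\partial_LU_I-\partial_IU_L\big).
\]
Exchange the entries of $I$ and $L$ one at a time, using the symmetry of $U$.
This writes $\partial_LU_I-\partial_IU_L$ as a sum of derivatives of order $\ell-2$ of components of $\cC U$.
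By \eqref{gain}, $\cI_I$ gains $\ell-1$ derivatives on $\cC U$, and the estimate follows.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{cone}]
By Lemma \ref{poly}, choose $M$ and $\lambda_1$ with $|\lambda_1-\frac{3-d}2|<\kappa/2$ such that $\mathfrak p_{\lambda_1+\ell-1}$ is not invertible on $X$.
Write $\lambda^*=2-d-\bar\lambda$.
On $H\times H$ define
\[
\mathfrak c_\lambda(\Phi,\Psi)=(\cC_\lambda\Phi,\cC_{\lambda^*}\Psi),\qquad
\mathfrak a^\tau_\lambda(\Phi,\Psi)=(\nabla_\lambda\Phi,\nabla_{\lambda^*}\Psi)+\tau^{-2}\mathfrak c_\lambda(\Phi,\Psi).
\]
By \eqref{parts}, if $\Phi$ is in the kernel of $\mathfrak a^\tau_\lambda$, then $\dv(A_\tau\nabla(r^\lambda\Phi))=0$ outside $K_M$.
The form $\mathfrak a^\tau_\lambda$ is coercive when $\lambda=\lambda^*$, and changing $\lambda$ perturbs it compactly.
It is therefore Fredholm of index zero.
It suffices to show that, for small $\tau$, it fails to be invertible at some point close to $\lambda_1$.

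By \eqref{J}, each $J_\lambda$ is injective with closed range.
Let $Z$ and $Z'$ be the orthogonal complements in $H$ of $J_{\lambda_1}X$ and $J_{\lambda_1^*}X$.
Consider the operators
\[
E_\lambda:X\times Z\to H,\qquad E'_\lambda:X\times Z'\to H,
\]
both given by $(\varphi,\Psi)\mapsto J_\lambda\varphi+\Psi$.
They are entire in $\lambda$, and they are compact perturbations of the isomorphisms $E_{\lambda_1}$ and $E'_{\lambda_1^*}$, respectively.
Hence both are invertible outside a discrete set.
Fix $\lambda_2$ outside this set with $\operatorname{Re}\lambda_2=1-\frac d2$, so that $\lambda_2^*=\lambda_2$.

Both $Z$ and $Z'$ are complements of $J_{\lambda_2}X$.
By Lemma \ref{closed} and \eqref{J}, $\cC_{\lambda_2}$ maps each of them isomorphically onto the same closed subspace $\cC_{\lambda_2}H$ of $L^2(S)$.
Thus $\mathfrak c_{\lambda_2}$ is an invertible form on $Z\times Z'$.
By \eqref{J}, $\mathfrak p_{\lambda_2+\ell-1}$ is coercive on $X$.
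It follows that the form
\[
\mathfrak b^0_\lambda\big((\varphi,\Phi),(\psi,\Psi)\big)=\mathfrak p_{\lambda+\ell-1}(\varphi,\psi)+\mathfrak c_\lambda(\Phi,\Psi),
\qquad(\varphi,\Phi)\in X\times Z,\quad(\psi,\Psi)\in X\times Z',
\]
is invertible at $\lambda_2$.
It is entire in $\lambda$, it differs from $\mathfrak b^0_{\lambda_2}$ by a compact form, and it is not invertible at $\lambda_1$.

On the same spaces define
\[
\mathfrak b^\tau_\lambda\big((\varphi,\Phi),(\psi,\Psi)\big)=\mathfrak a^\tau_\lambda\big(J_\lambda\varphi+\tau\Phi,\;J_{\lambda^*}\psi+\tau\Psi\big).
\]
By \eqref{J}, the penalty term contributes exactly $\mathfrak c_\lambda(\Phi,\Psi)$, and
\[
(\nabla_\lambda J_\lambda\varphi,\nabla_{\lambda^*}J_{\lambda^*}\psi)=\mathfrak p_{\lambda+\ell-1}(\varphi,\psi).
\]
Every other term carries a factor $\tau$.
So $\mathfrak b^\tau_\lambda=\mathfrak b^0_\lambda+O(\tau)$ in norm, locally uniformly in $\lambda$.
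By Lemma \ref{rouche}, for small $\tau$ the form $\mathfrak b^\tau_\lambda$ is not invertible at some $\lambda$ as close to $\lambda_1$ as we wish.
For such $\lambda$, both $E_\lambda$ and $E'_{\lambda^*}$ are isomorphisms.
Hence $\mathfrak a^\tau_\lambda$ is not invertible.
\end{proof}

\begin{remark}
For $d=4,5$ we have $m_d=d$, and \eqref{penal} gives the Lam\'e operator
\[
(1+2\tau^{-2})\Delta-2\tau^{-2}\nabla\dv .
\]
Its coefficients are elliptic in the sense of \eqref{ell}, but they lie outside the physical range of elasticity.
\end{remark}

\section{Proof of Theorems \ref{thm3} and \ref{thm4}}\label{s-end}

In view of Lemma \ref{positive}, only the counterexamples remain.

\begin{proof}[\bf Proof of Theorem \ref{thm3}]
Suppose that \eqref{range} fails.
By \eqref{dual}, we need consider only two cases: $\sigma\le-1$, or else $-1<\sigma<p-1$ and $\frac{d+\sigma}p<\frac{d-1}2$.

In the first case let $\Omega$ be the unit ball.
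Let $u$ be smooth and equal to the harmonic function $x_1(1-|x|^{-d})$ for $|x|\ge\frac12$.
Then $\Delta u$ has compact support and integral zero, so $-\Delta u=\dv f$ for some $f\in C_0^\infty(\Omega)$.
Since $\nabla u\ne0$ a.e.\ on $\partial\Omega$, we have $\int_\Omega|\nabla u|^p\delta^\sigma=\infty$.

In the second case, take $A$ and $U$ from Theorem \ref{cone}, with $\kappa$ so small that
\[
1-\frac d2<\operatorname{Re}\lambda<1-\frac{d+\sigma}p .
\]
Let $\Omega=B(0,1)\setminus K_M$, which is a Lipschitz domain.
By the first inequality, the real and imaginary parts of $U$ are local solutions in $B(0,\frac12)$.
In $B(0,\frac14)$ the function $\delta$ is homogeneous of degree one.
By the second inequality,
\[
\int_{B(0,1/4)}|\nabla U|^p\delta^\sigma\,dx\ge c\int_0^{1/4}r^{p(\operatorname{Re}\lambda-1)+\sigma+d-1}\,dr=\infty .
\]
Thus $R(A,p,\delta^\sigma)$ fails, and by Theorem \ref{thm1} so does \eqref{dist}.
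\end{proof}

\begin{remark}\label{rem-D}
Let $d\ge4$.
For constant symmetric systems, the Dirichlet problem with $L^p$ boundary data is solvable in Lipschitz domains when $2\le p\le\frac{2(d-1)}{d-3}$ \cite{S06}.
Given a larger $p$, take $U$ and $\Omega$ as above, with $\kappa$ small.
By boundary regularity away from the vertex, $\Phi$ is bounded, and so $U$ has bounded boundary values.
Near the vertex its nontangential maximal function, for a large aperture, is comparable to $|x|^{\operatorname{Re}\lambda}$.
This belongs to $L^2(\partial\Omega)$ but not to $L^p(\partial\Omega)$.
By uniqueness for the $L^2$ problem, the $L^p$ problem is not solvable.
Hence the exponent $\frac{2(d-1)}{d-3}$ cannot be increased for the class of symmetric second-order systems.
\end{remark}

That nonsymmetric systems can behave badly in planar Lipschitz domains was shown by Verchota and Vogel \cite{VV}.
We use an explicit corner solution and keep track of the angle.

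\begin{proof}[\bf Proof of Theorem \ref{thm4}]
Let $13\gamma\le|\sigma|<1$.
By \eqref{dual} we may assume that $\sigma<0$.
Put $w=a+ib$, where $b=\frac\pi2-\theta=\frac\pi2\gamma$ and $\sinh a=\sin\theta$.
Then $|\sinh w|^2=\sinh^2a+\sin^2b=1$.
Hence $\sinh|w|\ge1$, and $|w|^2>0.77$.
Consider the complex operator
\[
\mathcal L=\frac i{\sinh w}\big(\partial_1^2-2\cosh w\,\partial_1\partial_2+\partial_2^2\big)+\partial_3^2+\dots+\partial_d^2 .
\]
Its symmetric coefficient matrix has a real orthonormal basis of eigenvectors.
The eigenvalues are $\zeta$, $\zeta^{-1}$ and, if $d\ge3$, also $1$, where
\[
\zeta=-i\tanh\frac w2=\frac{e^{-i\theta}}{\cosh a+\cos b}.
\]
Separating real and imaginary parts, we obtain an elliptic matrix $A$ of angle $\theta$ with $m=2$.

Let $\lambda=\pi i/w$.
Using principal branches, the nonzero function
\[
u=(x_1+e^wx_2)^\lambda-(x_1+e^{-w}x_2)^\lambda
\]
solves $\mathcal Lu=0$ for $x_1,x_2>0$.
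It vanishes for $x_2=0$, and also for $x_1=0$, because $e^{\lambda w}=e^{-\lambda w}$.
Moreover,
\[
0<2\operatorname{Re}\lambda=\frac{\pi^2\gamma}{|w|^2}<13\gamma\le-\sigma .
\]
Thus, in $\Omega=(0,1)^d$, $u$ is a local solution near $(0,0,\frac12,\dots,\frac12)$, while $|\nabla u|^2\delta^\sigma$ is not integrable near that point.
By Theorem \ref{thm1}, \eqref{dist} fails for $p=2$.
\end{proof}

\end{document}
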